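\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sn}{\sigma\cdot\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\title[On sharp Hardy--Dirac inequalities]{On sharp Hardy--Dirac inequalities for arbitrary charge distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the critical Hardy inequality for the Dirac operator keeps its sharp constant when the point charge is replaced by any probability measure. This settles the conjecture of Esteban, Lewin and S\'er\'e that both critical charges of the Dirac--Coulomb operator equal $1$. Their stronger conjecture, that a point nucleus gives the lowest eigenvalue, is proved for small and for nearly critical total charges.
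\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Inequalities of \emph{Hardy} and \emph{Caffarelli--Kohn--Nirenberg} type \cite{CKN} measure how much Coulomb attraction the kinetic energy can withstand. Two sharp instances, for $u\in C_c^\infty(\R^3)$, are
\[
\int\frac{|u|^2}{|x|}\le\int|x|\,|\nabla u|^2
\qquad\mbox{and}\qquad
\int\frac{|u|^2}{|x|}\le\|\nabla u\|_{L^2}\|u\|_{L^2}.
\]
Both come from $\int|u|^2/|x|\le\int|u||\nabla u|$, whose right-hand side is translation invariant. One may therefore average the pole against a probability measure $\mu$. With
\[
V_\mu(x):=\int\frac{d\mu(a)}{|x-a|},
\]
this gives, for $m\ge0$ and $s>0$,
\begin{equation}\label{scalar}
2s\int V_\mu|u|^2\le\int\frac{|\nabla u|^2}{m+V_\mu}+s^2\int(m+V_\mu)|u|^2 .
\end{equation}
For sharp constants in the scalar theory we refer to \cite{DEL,FLZ}. Nguyen and Squassina \cite{NS} showed that the gradient in the Hardy and Caffarelli--Kohn--Nirenberg inequalities can be traded for nonlocal nonconvex energies, and, through a diamagnetic inequality, for magnetic ones.

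\medskip
In relativistic quantum mechanics the gradient is replaced by $\sn$, where $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices. The counterpart of \eqref{scalar}, for $0<s\le1$, is
\begin{equation}\label{main}
2s\int V_\mu|\varphi|^2\le\int\frac{|\sn\varphi|^2}{m+V_\mu}+s^2\int(m+V_\mu)|\varphi|^2,
\qquad\varphi\in C_c^\infty(\R^3;\C^2).
\end{equation}
For $\mu=\delta_0$ this is the sharp \emph{Hardy--Dirac inequality} of Dolbeault, Esteban and S\'er\'e \cite{DES}; see also \cite{DELV}, and \cite{BDE} for several separated poles. For general $\mu$ the averaging argument breaks down. Indeed, $|\sn\varphi|$ does not control $|\nabla|\varphi||$, and the convexity of $V\mapsto1/(m+V)$ goes the wrong way.

The general case was studied by Esteban, Lewin and S\'er\'e \cite{ELS1,ELS2,ELS3}. Let
\[
D_0=-i\alpha\cdot\nabla+\beta,\qquad
\alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\qquad
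\beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix},
\]
and set, for $0<\nu<1$,
\begin{equation}\label{minmax}
\lambda_1(\nu):=\inf_\mu\ \inf_{\varphi\ne0}\ \sup_{\chi}\
\frac{\la\Psi,(D_0-\nu V_\mu)\Psi\ra_{L^2}}{\|\Psi\|_{L^2}^2},
\qquad\Psi=(\varphi,\chi)\in C_c^\infty(\R^3;\C^4).
\end{equation}
For fixed $\mu$, the min-max is the lowest eigenvalue of $D_0-\nu V_\mu$ in the gap $(-1,1)$, unless this eigenvalue has dived into the lower continuum \cite{ELS1}. For $\mu=\delta_0$ it equals $\sqrt{1-\nu^2}$. The \emph{critical charges} are
\[
\nu_0:=\sup\{\nu<1:\lambda_1(\nu)>0\},\qquad
\nu_1:=\sup\{\nu<1:\lambda_1(\nu)>-1\}.
\]
Using an inequality of Tix \cite{Tix}, it is shown in \cite{ELS2} that
\begin{equation}\label{known}
0.906\approx\frac2{\pi/2+2/\pi}\le\nu_0\le\nu_1\le1 .
\end{equation}
Esteban, Lewin and S\'er\'e conjectured that $\nu_0=\nu_1=1$ and, more strongly, that $\lambda_1(\nu)=\sqrt{1-\nu^2}$ for all $\nu<1$. These two statements correspond to \eqref{main} for $s=1$ and for all $s\le1$, respectively.

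\medskip
Our first result settles the critical case.

\begin{theorem}[Critical Hardy--Dirac inequality]\label{thm1}
Let $\mu$ be a probability measure on $\R^3$ and $\varphi\in C_c^\infty(\R^3;\C^2)$. Then
\begin{enumerate}
\item[i)] $\displaystyle\int V_\mu|\varphi|^2\le\int\frac{|\sn\varphi|^2}{V_\mu}$,
\item[ii)] $\displaystyle\int V_\mu|\varphi|^2\le\int\frac{|\sn\varphi|^2}{m+V_\mu}+m\int|\varphi|^2$ \ for every $m>0$.
\end{enumerate}
\end{theorem}

The constants are optimal already for $\mu=\delta_0$ \cite{DES,DELV}. Theorem~\ref{thm1} is the case $s=1$ of the next result.

\begin{theorem}[Sharp Hardy--Dirac inequalities]\label{thm2}
There are universal constants $0<s_1<s_2<1$ such that \eqref{main} holds for every probability measure $\mu$ and every $m\ge0$
\begin{enumerate}
\item[i)] if $s_2\le s\le1$,
\item[ii)] if $0<s\le s_1$.
\end{enumerate}
\end{theorem}

In spectral terms, we obtain

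\begin{corollary}\label{cor}
There are $0<\nu_-<\nu_+<1$ and $c>0$ such that
\begin{enumerate}
\item[i)] $\lambda_1(\nu)=\sqrt{1-\nu^2}$ for $\nu\in(0,\nu_-]\cup[\nu_+,1)$,
\item[ii)] $\lambda_1(\nu)\ge c\sqrt{1-\nu^2}$ for all $\nu\in(0,1)$. In particular, $\nu_0=\nu_1=1$.
\end{enumerate}
\end{corollary}

We are not aware of an earlier improvement of \eqref{known}, nor of a proof of $\lambda_1(\nu)=\sqrt{1-\nu^2}$ for any $\nu>0$.

\begin{remark}\rm
We do not prove \eqref{main} for $s_1<s<s_2$, so the stronger conjecture is left open for intermediate charges. The intervals in Theorem~\ref{thm2} are short, and we have not tried to optimize them.
\end{remark}

Let us describe the proofs. If \eqref{main} fails, there is a bound state $\Psi$ for a potential $W<V_\mu$. For $s$ near $1$ we show that $\Psi$ obeys a \emph{nonlinear} Hardy inequality around every point $a$. For $s=1$ its leading part is
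\[
\int|\Psi|\,e^{-|x-a|}\,W\Big(W-\frac1{|x-a|}\Big)\,dx\ge0 .
\]
Unlike the quadratic inequality, this one can be averaged in $a$, and the average is negative. For $s<1$ the weights must first be made comparable for different $a$. Powers of $|\Psi|$ are familiar in Bochner-type identities for spinors from the work of Hijazi \cite{Hij} and of Frank and Loss \cite{FL}. We combine this idea with identities on the spheres centred at $a$, tuned so that nothing is lost on the hydrogenic ground state. For small $s$ we argue by duality instead. There we split $\varphi$ into mean and oscillation on spheres, as is done on annuli in \cite{CKN,NS}.

\medskip
Section~\ref{s2} contains the nonlinear inequality. Sections~\ref{s3} and \ref{s4} prove the two parts of Theorem~\ref{thm2}, and Section~\ref{s5} deduces Corollary~\ref{cor}. From now on, $\la\cdot,\cdot\ra$ is the \emph{real part} of the Hermitian product of $\C^2$ or $\C^4$.

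\section{A nonlinear Hardy inequality}\label{s2}

Let $0\le\gamma\le1/10$, $\nu=\sqrt{1-\gamma^2}$ and $s=1-\gamma$, so that $s^2+\nu^2=2s$. Let $W$ be real, smooth and bounded. Let $\Psi:\R^3\to\C^4$ be smooth, with $\Psi$ and $\nabla\Psi$ bounded, and assume that
\begin{equation}\label{dirac}
D_0\Psi=Z\Psi,\qquad Z:=\gamma+\nu W .
\end{equation}
We write $r=|x|$ and $n=x/r$, and compare $\Psi$ with the hydrogenic ground state through
\[
u_0:=r^{-s}e^{-\nu r},\qquad Z_0:=\gamma+\frac\nu r,\qquad z:=Z-Z_0 .
\]
On the open set $\Omega=\{x\ne0:\Psi(x)\ne0\}$, put
\[
u:=|\Psi|,\qquad e:=\Psi/u,\qquad y:=\nabla\log(u/u_0).
\]
At a point of $\Omega$, choose an orthonormal basis $\tau_1,\tau_2,\tau_3=n$ of $\R^3$. Let $\partial_j$ be the derivative along $\tau_j$ and $y_j=y\cdot\tau_j$. By the anticommutation relations, the vectors
\[
e_0:=ie,\qquad e_j:=(\alpha\cdot\tau_j)e\quad(j=1,2,3)
\]
are orthonormal for $\la\cdot,\cdot\ra$. For $X\in\C^4$ we set
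\[
X_j:=\la X,e_j\ra,\qquad X_\top:=X_1\tau_1+X_2\tau_2\in\R^3,\qquad X^\sharp:=X-X_1e_1-X_2e_2 .
\]
With $\mathcal D:=\sum_{j=1,2}(\alpha\cdot\tau_j)\partial_j$, define
\[
A:=\mathcal De-\frac{\nu e_0+se_3}{r},\qquad B:=(\alpha\cdot n)\partial_3e,\qquad f:=i\beta e-\gamma e_0-\nu e_3,
\]
\[
\xi:=\gamma f_3-\nu f_0,\qquad N:=|\partial_1e|^2+|\partial_2e|^2-\tfrac12|\mathcal De|^2 .
\]
These quantities do not depend on the choice of $\tau_1,\tau_2$.

\begin{lemma}\label{lem-id}
In $\Omega$ we have
\begin{equation}\label{alg}
\begin{gathered}
A+B+f=ze_0-\sum_{j=1}^3y_je_j,\qquad B_3=0,\qquad N\ge\tfrac12|A_\top|^2,\\
|f|^2=-2(\gamma f_0+\nu f_3),\qquad(\beta f)_\top=-\gamma f_\top ,
\end{gathered}
\end{equation}
and
\begin{align}
\frac{\dv(uu_0\,y)}{uu_0}&=\frac{\nu A_0+sA_3}{r}+\tfrac12|A|^2+N+|B|^2-2Z_0z-z^2,\label{i1}\\
\dv A_\top&=\frac{\nu A_0-\gamma A_3}{r}+\tfrac12|A|^2-N,\label{i2}\\
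\dv f_\top&=2(\gamma A_0+\nu A_3)-\frac{2\xi}r+2\la f,A\ra,\label{i3}\\
\partial_3\xi&=2B_0-2\la\beta f,B\ra.\label{i4}
\end{align}
\end{lemma}

\begin{proof}
The first relation in \eqref{alg} is the equation $\alpha\cdot\nabla\Psi=i(Z-\beta)\Psi$ divided by $u$. Since $|e|=1$, the vector $(\alpha\cdot\tau_j)\partial_je$ is orthogonal to $e_j$. Hence $B_3=0$. Moreover, $X=(\alpha\cdot\tau_1)\partial_1e-(\alpha\cdot\tau_2)\partial_2e$ satisfies $X_1=-A_1$ and $X_2=A_2$, while $N=|X|^2/2$. The formula for $|f|^2$ expresses $|i\beta e|=1$. Finally,
\begin{equation}\label{betaf}
e_0-\beta f=\gamma\, i\beta e+\nu\beta(\alpha\cdot n)e,
\end{equation}
and $(\alpha\cdot\tau_j)\beta(\alpha\cdot n)$ is anti-Hermitian for $j=1,2$. This proves \eqref{alg}.

Put $S=\mathcal De$ and note that
\begin{equation}\label{S2}
\tfrac12|S|^2=\frac s{r^2}+\frac{\nu A_0+sA_3}r+\tfrac12|A|^2 .
\end{equation}
Equation \eqref{dirac} gives $\Delta\Psi=(1-Z^2)\Psi+i(\alpha\cdot\nabla Z)\Psi$. Taking the product with $e$, we find $\Delta u/u=|\nabla e|^2+1-Z^2$. A direct computation gives $\Delta u_0/u_0=s/r^2+1-Z_0^2$. Subtracting and using \eqref{S2}, we obtain \eqref{i1}.

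For any vector field $T$,
\begin{equation}\label{tang}
\dv\big(T-(T\cdot n)n\big)=\sum_{j=1,2}\tau_j\cdot\partial_jT-\frac2r\,T\cdot n .
\end{equation}
For $T=\la\alpha e,S\ra$ the tangential part is $A_\top$, and the sum in \eqref{tang} is $|S|^2+\la e,\mathcal DS\ra$. Since $S=\alpha\cdot\nabla e-(\alpha\cdot n)(n\cdot\nabla e)$ and $\partial_jn=\tau_j/r$ for $j=1,2$,
\[
\mathcal DS=\sum_{j=1,2}\nabla^2e(\tau_j,\tau_j)-\frac2r\,\partial_3e+\frac1r(\alpha\cdot n)S .
\]
Thus $\dv A_\top=|S|^2-|\partial_1e|^2-|\partial_2e|^2-S_3/r$, which is \eqref{i2} by \eqref{S2}.

For $T=\la\alpha e,i\beta e\ra$ the tangential part is $f_\top$ and $T\cdot n=f_3+\nu$. As $i\alpha_k\beta$ is Hermitian, the sum in \eqref{tang} is
\[
2\la i\beta e,S\ra=2(\gamma A_0+\nu A_3)+2\la f,A\ra+\frac2r\big(\nu(f_0+\gamma)+s(f_3+\nu)\big),
\]
and \eqref{i3} follows. Lastly, $\xi=\la e,Me\ra$ with the Hermitian matrix $M=i\gamma(\alpha\cdot n)\beta-\nu\beta$. Hence $\partial_3\xi=2\la(\alpha\cdot n)Me,B\ra$, and $(\alpha\cdot n)Me$ is the vector in \eqref{betaf}. This gives \eqref{i4}.
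\end{proof}

We shall combine these identities with radial coefficients. Set
\begin{gather*}
\rho:=\frac1{4+r},\qquad p:=\frac{s\rho}{2\nu},\qquad\Lambda:=\frac1{Z_0-p},\qquad\ell:=\frac{\Lambda'}\Lambda,\qquad h:=\ell-\frac1r,\\
q:=\frac{\nu h}2+\gamma p,\qquad\theta:=1-r(2\nu p-\gamma h)=\gamma r\ell+4s\rho,\qquad\omega:=2\rho+\gamma r .
\end{gather*}
Note that $p\le\nu\rho/2$, because $s\le\nu^2$.

\begin{lemma}\label{lem-coef}
There is $\gamma_1\in(0,1/10]$ such that, for $0\le\gamma\le\gamma_1$ and all $r>0$, we have $0<\theta<1$ and $\Xi\le\frac9{10}\Gamma$, where $\Gamma:=\frac\nu2\min\{\ell,1/r\}$ and
\[
\Xi:=\frac{(\theta+|q|)^2}4+\frac{(|q|+2\gamma p)^2}3+\frac{(2|q|+\sqrt2\,p)^2}{2(1-\theta)}+\frac{9p^2}4+\frac{p^2}{4\omega}.
\]
\end{lemma}

\begin{proof}
We have $r\ell=(\nu-r^2\rho p)/(\nu-rp+\gamma r)$ and $rp\le\nu/2$. Therefore
\[
\frac\nu{\nu+2\gamma r}\le r\ell\le\frac{2\nu}{\nu+2\gamma r},\qquad 0<\theta\le\frac5r,\qquad p,\,|q|\le\frac1r,\qquad\Gamma\ge\frac{\nu^2}{2r(1+2\gamma r)}.
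\]
For $r\ge10$, the first four terms of $\Xi$ add up to at most $C(1/r+\gamma)\Gamma$, with $C$ universal. The last one is at most $\Gamma/(16\nu^2)$, since $\rho(1+2\gamma r)\le\omega/2$. So there is $R$ such that the claim holds for $r\ge R$ and all small $\gamma$.

Now let $\gamma=0$. Then
\[
\theta=4\rho=1-r\rho,\qquad p=\frac\rho2,\qquad0\le q=\frac{\rho\theta}{2(1+\theta)}\le\frac\rho4,\qquad r\Gamma=\frac12 .
\]
The first, second and fourth terms of $\Xi$ add up to at most $5.1\rho^2$, and $r\rho^2=\theta(1-\theta)/4$. Hence
\[
r\,\Xi\le1.28\,\theta(1-\theta)+0.19\,\theta+0.032\,(1-\theta)\le0.44<\tfrac9{10}\,r\Gamma .
\]
The functions $(1-\theta)/r$, $r\Xi$ and $r\Gamma$ of $(\gamma,r)$ extend continuously to a neighbourhood of $\{0\}\times[0,R]$, and the first is positive on that segment. The claim for $r\le R$ and small $\gamma$ follows by compactness.
\end{proof}

\begin{lemma}\label{lem-div}
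Let $0\le\gamma\le\gamma_1$ and $Y:=y-\theta A_\top+qf_\top+p\,\xi n$. Then, in $\Omega$,
\[
\frac{\dv(\Lambda uu_0Y)}{uu_0}\ge-2z-(1+\omega)\Lambda z^2+\frac\Lambda{40}|Y-y|^2 .
\]
\end{lemma}

\begin{proof}
Since $\nabla\log(uu_0)=y-2(s/r+\nu)n$ and $\dv n=2/r$,
\begin{multline*}
\frac{\dv(\Lambda uu_0Y)}{\Lambda uu_0}=\frac{\dv(uu_0y)}{uu_0}+\ell y_3-\theta\dv A_\top+q\dv f_\top+p\,\partial_3\xi\\
+\Big(p'+p\ell+\frac{2\gamma p}r-2\nu p\Big)\xi+y\cdot(Y-y).
\end{multline*}
Insert \eqref{i1}--\eqref{i4}. By \eqref{alg} we may write
\[
\ell y_3=-\ell(A_3+f_3),\qquad-2Z_0z=-\frac{2z}\Lambda-2p(A_0+B_0+f_0).
\]
The terms linear in $B_0$ cancel. The coefficients of $A_0$ and $A_3$ are
\[
\frac{\nu(1-\theta)}r+2\gamma q-2p=0\qquad\mbox{and}\qquad\frac{s+\gamma\theta}r-\ell+2\nu q=0 .
\]
Differentiating $1/\Lambda=Z_0-p$ gives $p'+p\ell=\gamma\ell+\nu h/r$. So the terms linear in $f$ are
\[
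-2pf_0-\ell f_3+(\gamma\ell-2\nu p)\xi=-(\nu\ell+2\gamma p)(\gamma f_0+\nu f_3)=\Big(\frac{\nu\ell}2+\gamma p\Big)|f|^2 .
\]
We have shown that $\dv(\Lambda uu_0Y)=uu_0(-2z-\Lambda z^2+\Lambda\mathcal R)$, where
\begin{multline*}
\mathcal R=\frac{1-\theta}2|A|^2+(1+\theta)N+|B|^2+\Big(\frac{\nu\ell}2+\gamma p\Big)|f|^2+2q\la f,A\ra-2p\la\beta f,B\ra\\
+(A+B+f)_\top\cdot(\theta A_\top-qf_\top)+p\,y_3\xi .
\end{multline*}
By \eqref{alg}, the last term equals $-pA_3\xi-\gamma pf_3^2+\nu pf_3(z-A_0-B_0)$. We use
\[
|\xi|\le|f|,\qquad|A_0|+|A_3|\le\sqrt2\,|A^\sharp|,\qquad|f|^2-f_3^2\ge|f_\top|^2,
\]
and separate the tangential components with the help of \eqref{alg}. This gives
\begin{align*}
\mathcal R\ge{}&(1+\theta)|A_\top|^2+\theta A_\top\cdot B_\top+|B_\top|^2+(\theta+q)f_\top\cdot A_\top+(2\gamma p-q)f_\top\cdot B_\top-\frac{\nu h}2|f_\top|^2\\
&+\frac{1-\theta}2|A^\sharp|^2+|B^\sharp|^2+\frac{\nu\ell}2|f|^2-|f|\Big((2|q|+\sqrt2\,p)|A^\sharp|+3p|B^\sharp|+p|z|\Big).
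\end{align*}
The first three terms add up to at least $|A_\top|^2+\frac34|B_\top|^2$. Consequently,
\begin{align*}
\mathcal R+\omega z^2\ge{}&|A_\top|^2+\tfrac34|B_\top|^2+\frac{1-\theta}2|A^\sharp|^2+|B^\sharp|^2+\omega z^2+\Gamma|f|^2\\
&-|f|\Big((\theta+|q|)|A_\top|+(|q|+2\gamma p)|B_\top|+(2|q|+\sqrt2\,p)|A^\sharp|+3p|B^\sharp|+p|z|\Big).
\end{align*}
By Young's inequality, the five mixed terms are absorbed by $19/20$ of the five corresponding squares, at the price $\frac{20}{19}\Xi|f|^2$. Lemma~\ref{lem-coef} then yields
\[
\mathcal R+\omega z^2\ge\tfrac1{20}\big(|A_\top|^2+\Gamma|f|^2\big).
\]
Finally, $|Y-y|\le|A_\top|+(p+|q|)|f|$, and $(p+|q|)^2\le\Xi\le\Gamma$ thanks to the third term of $\Xi$.
\end{proof}

Here is the inequality announced in the introduction.

\begin{theorem}\label{thm-nl}
Let $0\le\gamma\le\gamma_1$, $0<\delta\le1/20$ and $\kappa:=\gamma+\delta s$. Let $\phi$ be locally Lipschitz in $\R^3\setminus\{0\}$, with $e^\phi\le C\max\{1,1/r\}^\kappa$ and $|\nabla\phi|\le C\max\{1,1/r\}$. Then
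\[
\int|\Psi|^{1+\delta}\,r^\kappa e^{-(1-\delta)\nu r+\phi}
\Big[W\Big(W-\frac1r\Big)-\frac15\mathbf 1_{\{r<1\}}\Big(W-\frac1r\Big)^2+\frac{|\nabla\phi|^2}\delta\Big]dx\ge0 .
\]
\end{theorem}

\begin{proof}
Let $F\in L^1(\R^3)$ be the integrand, and put $G:=\Lambda u^{1+\delta}u_0^{1-\delta}e^\phi\,Y$. We have
\[
(\delta y+\nabla\phi)\cdot Y\ge\frac\delta2|Y|^2-\frac\delta2|Y-y|^2+\nabla\phi\cdot Y\ge-\frac{|Y-y|^2}{40}-\frac{|\nabla\phi|^2}{2\delta}.
\]
So Lemma~\ref{lem-div} gives
\[
\dv G\ge-u^{1+\delta}u_0^{1-\delta}e^\phi\Big(2z+(1+\omega)\Lambda z^2+\frac\Lambda{2\delta}|\nabla\phi|^2\Big).
\]
Next, $r/(\nu\Lambda)\ge1+\gamma r-r\rho/2=\frac12+\omega$. Thus $(1+\omega)\nu\Lambda/r$ is at most $2$ everywhere, and at most $8/5$ for $r<1$, where $\omega\ge2/5$. Since $z=\nu(W-1/r)$ and $ru_0^{1-\delta}=r^\kappa e^{-(1-\delta)\nu r}$, we obtain
\begin{equation}\label{divG}
\dv G\ge-2\nu F\quad\mbox{in }\Omega .
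\end{equation}
Moreover,
\begin{equation}\label{sizeG}
|G|\le Cu^\delta\big(|\nabla\Psi|+u+u/r\big)\,r^\kappa e^{-(1-\delta)\nu r+\phi}.
\end{equation}

It remains to integrate across the zeros of $\Psi$. Let $0\le\zeta\in C_c^\infty(\R^3\setminus\{0\})$, and test \eqref{divG} with $\zeta\min\{1,(u/\varepsilon-1)_+\}$. By \eqref{sizeG}, differentiating the second factor produces an error of at most
\[
C\varepsilon^{\delta-1}\int_{\{u<2\varepsilon\}}\zeta\,\big(|\nabla\Psi|^2+\varepsilon^2\big).
\]
This is $O(\varepsilon^\delta)$. Indeed, if $w$ is a real component of $\Psi$ and $w_\varepsilon$ is its truncation at the levels $\pm2\varepsilon$, then
\[
\int_{\{|w|<2\varepsilon\}}\zeta|\nabla w|^2=-\int w_\varepsilon\dv(\zeta\nabla w)=O(\varepsilon).
\]
Hence $2\nu\int\zeta F\ge\int_\Omega G\cdot\nabla\zeta$. By \eqref{sizeG}, $G$ is $O(1/r)$ at the origin and decays exponentially at infinity. We conclude by letting $\zeta$ increase to $1$.
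\end{proof}

\section{The critical and nearly critical inequalities}\label{s3}

We begin with two reductions.

\begin{lemma}\label{lem-red}
Fix $s$. If \eqref{main} holds for one $m>0$ and for all $\mu$ in a weakly dense set of probability measures, then it holds for all $m\ge0$ and all $\mu$.
\end{lemma}

\begin{proof}
If $\mu_j\to\mu$ weakly, then $V_{\mu_j}\to V_\mu$ in $L^1_{\rm loc}$. For $m>0$, both sides of \eqref{main} pass to this limit. Dilating $\varphi$ and $\mu$ changes $m$ into any other positive number. The case $m=0$ follows by monotone convergence.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm1} and of Theorem~\ref{thm2} i).}
Fix $\delta=10^{-4}$ and let $0\le\gamma=1-s\le\min\{\gamma_1,\delta\}$, so that $\kappa\le2\delta$. Take $m=(1+\gamma)/\nu$. Divided by $\nu$, inequality \eqref{main} becomes
\begin{equation}\label{form}
\nu\int V|\varphi|^2\le\int\frac{|\sn\varphi|^2}{1+\gamma+\nu V}+(1-\gamma)\int|\varphi|^2,\qquad V:=V_\mu .
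\end{equation}
By Lemma~\ref{lem-red} we may assume that $\mu$ has a smooth, compactly supported density. Suppose that \eqref{form} fails.

\medskip\noindent$\bullet$ {\bf Step 1:} A bound state. For $0\le t\le1$, consider
\[
\sup_{0\ne\varphi\in H^1}\ \frac{t\nu\int V|\varphi|^2}{\int(1+\gamma+t\nu V)^{-1}|\sn\varphi|^2+(1-\gamma)\int|\varphi|^2}.
\]
Since $V$ is bounded and $\|\sn\varphi\|_{L^2}=\|\nabla\varphi\|_{L^2}$, the denominator is equivalent to $\|\varphi\|_{H^1}^2$. Since $V$ vanishes at infinity, the supremum is attained. It is continuous in $t$, vanishes at $t=0$, and exceeds $1$ at $t=1$. So it equals $1$ for some $t\in(0,1)$. Let $\varphi$ be a maximizer for this $t$, and put
\[
W:=tV,\qquad\Psi:=\Big(\varphi,\ \frac{-i\sn\varphi}{1+\gamma+\nu W}\Big).
\]
The Euler--Lagrange equation is \eqref{dirac}. All derivatives of $W$ are bounded, so $\Psi\in H^k$ for every $k$. Theorem~\ref{thm-nl} therefore applies, with any point $a$ as the origin.

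\medskip\noindent$\bullet$ {\bf Step 2:} Choice of the weights. Write $\overline X=\int X_a\,d\mu(a)$ and set
\[
r_a:=|x-a|,\quad v_a:=\frac1{r_a},\quad\tilde v_a:=\max\{1,v_a\},\quad\tilde W:=\max\{1,W\},\quad d_a:=|\tilde v_a-\tilde W| .
\]
We choose
\[
\phi_a:=\kappa\int\big(\tanh t_{ab}-t_{ab}\big)\,d\mu(b),\qquad t_{ab}:=\log(\tilde v_b/\tilde v_a).
\]
Since $|\nabla t_{ab}|\le\tilde v_a+\tilde v_b$ and $\tanh^2t_{ab}\le|\tanh t_{ab}|\le2|\tilde v_a-\tilde v_b|/(\tilde v_a+\tilde v_b)$,
\begin{equation}\label{gradphi}
|\nabla\phi_a|\le2\kappa\,(d_a+\overline d).
\end{equation}
Also $e^{\phi_a}\le e^\kappa\tilde v_a^\kappa$. Thus $\phi_a$ is admissible, uniformly in $a$. Put
\[
E(r):=\max\{1,r\}^\kappa e^{-(1-\delta)\nu r},\quad
g(v):=\int\tanh\log\frac{\tilde v_b}v\,d\mu(b),\quad
k_a:=e^{\kappa(g(\tilde v_a)-g(\tilde W))},
\]
and $E_a:=E(r_a)$. Then
\[
r_a^\kappa e^{-(1-\delta)\nu r_a+\phi_a}=P\,E_ak_a,\qquad P:=\exp\big(\kappa g(\tilde W)-\kappa\,\overline{\log\tilde v}\big),
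\]
where $P$ does not depend on $a$. Theorem~\ref{thm-nl} and Fubini's theorem give
\begin{equation}\label{avg}
\int|\Psi|^{1+\delta}P\,\overline I\,dx\ge0,\qquad
I_a:=E_ak_a\Big[W(W-v_a)-\tfrac15\mathbf 1_{\{r_a<1\}}(W-v_a)^2+\frac{|\nabla\phi_a|^2}\delta\Big].
\end{equation}

\medskip\noindent$\bullet$ {\bf Step 3:} We show that $\overline I<0$ almost everywhere, which contradicts \eqref{avg}. From
\[
|g(\tilde v_a)-g(\tilde W)|\le\min\{2,|\log(\tilde v_a/\tilde W)|\}\le4d_a/\tilde W
\]
we get $\frac12\le k_a\le2$ and $|k_a-1|\le8\kappa d_a/\tilde W$. Let $c_a:=|W-v_a|$ if $d_a\ne0$, and $c_a:=0$ otherwise. Then $d_a\le c_a$, and \eqref{gradphi} yields
\[
I_a\le E_aW(W-v_a)+E_a\Big[8\kappa c_a^2-\tfrac1{10}\mathbf 1_{\{r_a<1\}}c_a^2+\frac{16\kappa^2}\delta\big(c_a^2+(\overline d)^2\big)\Big].
\]
Put $E_*:=E(1/W)$. As $E$ is decreasing, $(E_a-E_*)W(W-v_a)\le0$. If $r_a\ge1$ and $c_a\ne0$, then $v_a<W$. In this case $(\log E)'\le-\frac12$ gives $E_*\ge E_a\big(1+\frac12(r_a-1/W)\big)$, whence
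\[
(E_a-E_*)W(W-v_a)\le-\tfrac12r_aE_ac_a^2\le-\tfrac12E_ac_a^2 .
\]
So, for every $a$,
\begin{equation}\label{Ia}
I_a\le E_*W(W-v_a)-\Big(\frac1{10}-8\kappa-\frac{16\kappa^2}\delta\Big)E_ac_a^2+\frac{16\kappa^2}\delta E_a(\overline d)^2 .
\end{equation}
Since $\overline{\tilde v}\ge\max\{1,V\}\ge\tilde W$, we have $\overline d\le2\,\overline{(\tilde v-\tilde W)_+}$. Both $E_a$ and $(\tilde v_a-\tilde W)_+^2$ are nonincreasing functions of $r_a$. The Cauchy--Schwarz inequality and Chebyshev's integral inequality thus give
\[
\overline E\,(\overline d)^2\le4\,\overline E\ \overline{(\tilde v-\tilde W)_+^2}\le4\,\overline{Ec^2}.
\]
Note that $8\kappa+80\kappa^2/\delta\le336\,\delta<\frac1{10}$. Averaging \eqref{Ia}, we conclude that $\overline I\le E_*W(W-V)<0$.

This proves Theorem~\ref{thm2} i) with $s_2=1-\min\{\gamma_1,\delta\}$. Theorem~\ref{thm1} is the case $s=1$. \qed

\section{The inequality for small charges}\label{s4}

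For $a\in\R^3$ we keep the notation $r_a,v_a$, and set
\[
n_a:=\frac{x-a}{r_a},\qquad L_a:=-i(x-a)\times\nabla,\qquad K_a:=1+\sigma\cdot L_a .
\]
We recall some standard facts (see \cite[Section 4.6]{Tha}). The operator $K_a$ is self-adjoint on each sphere centred at $a$, with spectrum $\mathbb Z\setminus\{0\}$. The eigenspace for $1$ consists of the constant spinors. The eigenspace for $-1$ consists of the spinors $(\sigma\cdot n_a)c$ with $c\in\C^2$. Moreover,
\begin{equation}\label{polar}
L_a^2=K_a(K_a-1),\qquad(\sigma\cdot n_a)(\sn)=\partial_{r_a}+\frac{1-K_a}{r_a}.
\end{equation}
Given $\varphi\in C_c^\infty(\R^3;\C^2)$, let $\varphi_a^0$, $\varphi_a^-$ and $\pi_a$ be its components in $\{K_a=1\}$, $\{K_a<0\}$ and $\{K_a=-1\}$. Put $\varphi_a^\perp:=\varphi-\varphi_a^0$ and
\[
\mathcal E_a:=\int v_a\la\varphi_a^\perp,|K_a|\varphi_a^\perp\ra,\qquad
\mathcal M_{ab}:=\int\min\{v_a,v_b\}\,|n_a-n_b|^2|\varphi|^2 .
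\]
In this section, $C$ stands for universal constants.

\begin{lemma}\label{lem-two}
For all $a,b\in\R^3$ we have
\begin{enumerate}
\item[i)] $\displaystyle\int v_b|w|^2\le C\int v_a\la w,|K_a|w\ra$ for every spinor $w$ for which the right-hand side is finite,
\item[ii)] $\displaystyle\int\frac{(v_a-v_b)^2}{v_a+v_b}|\varphi|^2\le C(\mathcal M_{ab}+\mathcal E_a+\mathcal E_b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $R:=|a-b|>0$. Put $n_*=(b-a)/R$. The fractional Hardy inequality $\int_{\R^2}|w|^2/|x|\le C\|w\|_{H^{1/2}(\R^2)}^2$ (see \cite{Her}) gives, in local charts,
\[
\int_{\mathbb S^2}\frac{|w(n)|^2}{|n-n_*|}\,dn\le C\|w\|^2_{H^{1/2}(\mathbb S^2)}.
\]
Since $r_b\ge\frac12r_a|n_a-n_*|$ and $1+L_a^2\le3K_a^2$, assertion i) follows sphere by sphere.

For ii), by symmetry it is enough to integrate over $\{r_a\ge r_b\}$. On this set $r_a\ge R/2$, and the weight is at most $v_bR^2/r_a^2\le4v_b$. The function $\varphi_a^0$ is constant on the spheres centred at $a$. By Newton's theorem, the mean of $v_b$ over such a sphere is at most $v_a$. By i), the integral is therefore bounded by
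\[
C\mathcal E_a+2\int_{\{r_a\ge R/2\}}\frac{R^2}{r_a^3}|\varphi_a^0|^2 .
\]
For $r_a\ge R/2$ we have $r_b\le3r_a$ and $|n_a-n_b|\ge|n_a\times n_b|=R|n_a\times n_*|/r_b$. Hence the spherical mean of $\min\{v_a,v_b\}|n_a-n_b|^2$ is at least $R^2/(Cr_a^3)$. The last integral is thus at most
\[
C\int\min\{v_a,v_b\}|n_a-n_b|^2|\varphi_a^0|^2\le C(\mathcal M_{ab}+\mathcal E_a).\qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm2} ii).}
By Lemma~\ref{lem-red} we may assume that $m=1$ and that $\mu$ has finite support. Let $V=V_\mu$, and let $Q$ be the right-hand side of \eqref{main} minus its left-hand side. A bar denotes the $\mu$-average in all the indices $a,b$. With $j(t):=(1-t)/(1+t)$, put
\[
\eta_a:=2\varphi_a^-+j(sr_a)\pi_a,\qquad\psi_a:=\varphi-\eta_a,\qquad\chi_a:=(\sigma\cdot n_a)\psi_a,\qquad\chi:=\int\chi_a\,d\mu(a).
\]
Lemma~\ref{lem-two} i) gives
\begin{equation}\label{eta}
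\int(v_a+v_b)|\eta_a|^2\le C\mathcal E_a .
\end{equation}
We have, pointwise,
\[
\frac{|\sn\varphi|^2}{1+V}\ge-2s\la\chi,\sn\varphi\ra-s^2(1+V)|\chi|^2,\qquad
|\chi|^2=\overline{|\psi_a|^2}-\Sigma,
\]
where $\Sigma:=\frac12\overline{|\chi_a-\chi_b|^2}$. Therefore
\begin{equation}\label{Q}
\frac Qs\ge\overline{J_a}+s\int V\Sigma-s\,\overline{R_{ab}},
\end{equation}
with $R_{ab}:=\int(v_b-v_a)(|\psi_a|^2-|\varphi|^2)$ and
\[
J_a:=-2\int\la\chi_a,\sn\varphi\ra-2\int v_a|\varphi|^2-s\int(1+v_a)\big(|\psi_a|^2-|\varphi|^2\big).
\]

\medskip\noindent$\bullet$ {\bf Step 1:} The one-centre term. We have $\psi_a=\operatorname{sgn}(K_a)\varphi-j(sr_a)\pi_a$. The operator $\partial_{r_a}+1/r_a$ is antisymmetric and commutes with $K_a$. So \eqref{polar} gives, with $t=sr_a$ and $j=j(t)$,
\[
J_a=2\int v_a\la\varphi,(|K_a|-1)\varphi\ra+\int v_a\big[2j-tj'-(t+s)(2j+j^2)\big]|\pi_a|^2 .
\]
Now $2j+j^2\le3$, and
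\[
2j-tj'-t(2j+j^2)=\frac{(1-t)^2(2+t)+2t}{(1+t)^2}\ge\frac12 .
\]
Hence $J_a\ge\frac14\mathcal E_a$ for $s\le1/12$.

\medskip\noindent$\bullet$ {\bf Step 2:} The variance. For any set $U$ of centres,
\[
\frac12\iint_{U\times U}|\chi_a-\chi_b|^2\,d\mu\,d\mu=\mu(U)\min_{c\in\C^2}\int_U|\chi_a-c|^2\,d\mu\le\mu(U)\,\Sigma .
\]
Take $U=\{a:v_a>\tau\}$ and integrate over $\tau>0$. This gives $V\Sigma\ge\frac12\overline{\min\{v_a,v_b\}|\chi_a-\chi_b|^2}$. Since $|\chi_a-\chi_b|\ge|n_a-n_b||\varphi|-|\eta_a|-|\eta_b|$, we infer from \eqref{eta} that
\[
\int V\Sigma\ge\tfrac14\overline{\mathcal M}-C\,\overline{\mathcal E}.
\]

\medskip\noindent$\bullet$ {\bf Step 3:} The remainder. For $\varepsilon>0$,
\[
R_{ab}\le\int|v_a-v_b|\big(2|\varphi||\eta_a|+|\eta_a|^2\big)
\le\varepsilon\int\frac{(v_a-v_b)^2}{v_a+v_b}|\varphi|^2+\Big(1+\frac1\varepsilon\Big)\int(v_a+v_b)|\eta_a|^2 .
\]
By Lemma~\ref{lem-two} ii) and \eqref{eta}, a small universal $\varepsilon$ gives $\overline{R_{ab}}\le\frac14\overline{\mathcal M}+C\,\overline{\mathcal E}$.

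Inserting the three bounds in \eqref{Q}, we get $Q\ge s(\frac14-Cs)\overline{\mathcal E}$. This is nonnegative when $s$ is below a universal constant $s_1$. \qed

\section{Results for the lowest eigenvalue}\label{s5}

\noindent{\bf Proof of Corollary~\ref{cor}.}
For $\lambda>-1$ and $\Psi=(\varphi,\chi)$, completing the square in $\chi$ gives
\[
\sup_\chi\,\la\Psi,(D_0-\nu V_\mu-\lambda)\Psi\ra_{L^2}=\int\frac{|\sn\varphi|^2}{1+\lambda+\nu V_\mu}+\int(1-\lambda-\nu V_\mu)|\varphi|^2 .
\]
Take $\lambda=\gamma=\sqrt{1-\nu^2}$. As in \eqref{form}, the right-hand side is nonnegative exactly when \eqref{main} holds with $s=1-\gamma$ and $m=(1+\gamma)/\nu$. By Theorem~\ref{thm2} and \eqref{minmax}, we get $\lambda_1(\nu)\ge\sqrt{1-\nu^2}$ for
\[
\nu\le\nu_-:=\sqrt{2s_1-s_1^2}\qquad\mbox{and for}\qquad\nu\ge\nu_+:=\sqrt{2s_2-s_2^2}.
\]
The choice $\mu=\delta_0$ gives equality, which proves i). Since $\lambda_1$ is nonincreasing, ii) follows with $c=1-s_2$. \qed

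\end{document}
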